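# Positive Lagrangians and stability in complex dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapota and Solomon deduce from three conjectures that positive Lagrangian branes form an abelian category. With a generation hypothesis, they also deduce that semistable objects have special Lagrangian representatives. We prove both conclusions, without those assumptions, for all ADE surfaces. On every K3 surface, with any Kähler form, we construct Harder–Narasimhan filtrations of vanishing cycles by special Lagrangian spheres. Finally, we show that the three conjectures cannot all hold on any Ricci-flat quartic surface.

## 1. Introduction

Let $(X,\omega,J,\Omega)$ be a Kähler manifold with a holomorphic volume form. We do not assume Ricci-flatness. Let $\mathcal D$ be the derived Fukaya category of compact immersed graded branes, as in [KS, §2.4]. Write $\theta_L$ for the grading of $L$, and put $Z(L)=\int_L\Omega$.

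A brane is *special of phase $c$* if $\theta_L\equiv c$. A *special sphere* is an embedded graded special Lagrangian sphere. Let $\mathcal A_c\subset\mathcal D$ consist of the objects isomorphic to a brane each of whose components either has phases in $(c-\pi,c)$ or is special of phase $c$. The category of positive branes is $\mathcal A=\mathcal A_{\pi/2}$.

### Previous results

The expected picture is due to Thomas–Yau [TY] and Joyce [J1].

- Kapota and Solomon assume their Conjectures 1.1, 1.2 and 1.4. They deduce that $\mathcal A$ is an admissible abelian subcategory with Harder–Narasimhan filtrations [KS, Theorems 1.7, 1.11]. Assuming the conjectures and split-generation for every $\mathcal A_c$, they obtain a stability condition whose semistable objects are the special branes [KS, Theorems 1.12, 1.13]. They verify the conjectures only in complex dimension one, using forthcoming papers.
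- In type $A$, Thomas [Th] builds stability conditions from matching spheres. Lotay–Oliveira [LO] prove Thomas's conjecture for circle-invariant Lagrangians in Gibbons–Hawking spaces.
- Fan [Fa] proves that stable objects are special in certain wrapped categories of products.
- In the compact case, Stoppa [St] proves "stable implies special" for the sphere mirror to the structure sheaf, on certain K3 surfaces near a large complex structure limit. He uses a strong form of mirror symmetry, known for particular families. He leaves the converse open.

### New results

From now on $\dim_{\mathbb C}X=2$. Write $\Omega\wedge\bar\Omega=2\rho^2\omega^2$ and $\tilde g=\rho g$, where $g$ is the Kähler metric.

**Theorem A.** *Let $(X,J,\Omega)$ be a smooth affine fibre of the semi-universal deformation of an ADE singularity of rank $r$, with its residue form. Let $\omega$ be any exact Kähler form for which $\tilde g$ is complete, with bounded curvature and injectivity radius bounded below. Then:*

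1. *Every $\mathcal A_c$ is the heart of a bounded t-structure on $\mathcal D$. It has finite length, and its simple objects are $r$ special spheres.*
2. *The pair $(\mathcal A,iZ)$ is a Bridgeland stability condition with the support property.*
3. *A nonzero object is semistable of geometric phase $c$ if and only if it is isomorphic to a special brane of phase $c$. It is stable if and only if it is isomorphic to a special sphere.*

The bounds on $\tilde g$ are the standing assumption of [KS, §5.2], and Kronheimer's ALE metrics satisfy them. No symmetry is required.

Now let $X$ be a K3 surface. Let $\mathscr K$ be the set of structures $(J',\Omega')$ joined to $(J,\Omega)$ by a smooth path along which $\omega$ remains Kähler. Call a Lagrangian sphere *accessible* if it is special for some member of $\mathscr K$. The notation $E\in E_1*\cdots*E_k$ means that $E$ is an iterated extension with these factors, $E_1$ being the subobject.

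**Theorem B.** *Let $X$ be any K3 surface with any Kähler form. Vanishing cycles of one-nodal Kähler degenerations are accessible. Dehn twists along accessible spheres, and their inverses, preserve accessibility. If $L\in\mathcal D$ is isomorphic to a graded accessible sphere, then:*

1. *$L\in A_1*\cdots*A_k$, where the $A_i$ are nonzero special branes of phases $c_1>\dots>c_k$. Each $A_i$ is an iterated extension of special spheres, and is unique up to isomorphism.*
2. *Every brane isomorphic to $L$ has $\max\theta\ge c_1$ and $\min\theta\le c_k$, and some brane attains both bounds. Moreover, $L\in\mathcal A_c$ if and only if $c-\pi<c_k\le c_1\le c$.*
3. *$L$ is isomorphic to a special brane if and only if there is no exact triangle $A\to L\to B$ of nonzero branes with $\min\theta_A>\max\theta_B$.*
4. *Suppose $L\in\mathcal A_c$, and no exact triangle $A\to L\to B$ of nonzero objects of $\mathcal A_c$ has $\arg Z(A)\ge\arg Z(B)$. Then $L$ is isomorphic to a special sphere.*

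The proof uses no mirror symmetry. On the mirror quartic and mirror double plane with ambient-irrational Kähler form, every Lagrangian sphere is isomorphic to a vanishing cycle [SS, §1.2]. There Theorem B covers all Lagrangian spheres.

**Theorem C.** *Let $X$ be a Ricci-flat K3 surface or a flat four-torus. Let $\gamma\in H_2(X;\mathbb Z)$ satisfy $\omega(\gamma)=0$ and $\gamma^2>0$, and put $c=\arg Z(\gamma)$.*

1. *There is a nonzero embedded brane $L$ with $\operatorname{Hom}^k(L,A)=0$ for all $A\in\mathcal A_c$ and $k\ne1,2$. Hence $\mathcal A_c$ is not the heart of a bounded t-structure on any full triangulated subcategory containing $L$.*
2. *If $X$ is a smooth quartic and $[\omega]$ is the hyperplane class, then $\mathcal A_c$ is not an admissible abelian subcategory.*

Such phases $c$ are dense when $[\omega]$ is rational. By (1), the hypotheses of [KS, Theorem 1.13] then never hold. This includes the square torus of [KS, §7]. By (2), **Conjectures 1.1, 1.2 and 1.4 of [KS] cannot all be true.** Joyce's conjectures allow singular Lagrangians and are not contradicted.

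We prove nothing in higher dimensions. We also do not construct a stability condition on the whole Fukaya category of a K3 surface.

## 2. Floer-theoretic and algebraic input

Like [KS], we take the foundations of immersed Floer theory [FOOO, AJ] as given. We work over an algebraically closed Novikov field $\Lambda$ and use the following standard properties.

**(F1)** $\operatorname{Hom}^*(E,F)$ is finite-dimensional, and $\operatorname{Hom}^k(E,F)\cong\operatorname{Hom}^{2-k}(F,E)^*$. Homology classes are additive on triangles, and $\chi(E,F)=-[E]\cdot[F]$.

**(F2)** Hamiltonian diffeomorphisms preserve isomorphism classes. For transverse branes, $\operatorname{Hom}^*(A,B)$ is computed by a complex generated by the intersection points. Their degrees are $(\theta_A-\theta_B+\beta_1+\beta_2)/\pi$, where $\beta_i\in(0,\pi)$.

**(F3)** Every closed embedded graded Lagrangian surface supports a brane. A graded sphere $S$ supports a unique one, and it is *spherical*: $\operatorname{Hom}^*(S,S)\cong H^*(S^2)$.

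**(F4)** For a sphere $S$ and a brane $L$, we have $\tau_SL\cong\operatorname{Cone}(\operatorname{Hom}^*(S,L)\otimes S\to L)$. In particular $\tau_SS\cong S[-1]$.

**(F5)** An extension of two branes is isomorphic to a brane on their disjoint union, with unchanged gradings [KS, Lemma 5.3 and its proof].

**(F6)** On a Stein surface, the Floer theory of branes inside a sublevel set of an exhausting plurisubharmonic function depends only on the structure on that set.

Property (F4) is Seidel's exact triangle [S3]; see [Oh, S4] for closed Calabi–Yau manifolds. Theorems B and C use it only for embedded $L$. Theorem A uses it for general branes only to prove generation. If one admits (F4) only for exact embedded branes, Theorem A holds inside the subcategory those branes generate.

**Lemma 1.** *If $\min\theta_A>\max\theta_B$, then $\operatorname{Hom}^{\le0}(A,B)=0$.*

*Proof.* After a small Hamiltonian perturbation, all generators have positive degree by (F2). ∎

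In particular, there are no morphisms of negative degree within $\mathcal A_c$.

Write $\langle\,\cdot\,\rangle$ for the generated triangulated subcategory. Call $E$ *rigid* if $\operatorname{Hom}^1(E,E)=0$. The next lemma is standard; parts (c) and (d) are Mukai's lemma in the form of [HMS].

**Lemma 2.**

*(a) Suppose $\operatorname{Hom}^{<0}(S_i,S_j)=0$ and $\operatorname{Hom}(S_i,S_j)=\delta_{ij}\Lambda$. Then the extension closure of the $S_i$ is a bounded heart on $\langle S_i\rangle$. It has finite length, with simple objects the $S_i$.*

*(b) Let $\mathcal H$ be a bounded heart on $\mathcal T\subset\mathcal D$. Then $\mathcal T$ is closed under summands. An object of $\mathcal T$ with no negative-degree morphisms to or from $\mathcal H$ lies in $\mathcal H$.*

*(c) If $A\to E\to B$ is an exact triangle with $\operatorname{Hom}(A,B)=0$ and $E$ rigid, then $A$ and $B$ are rigid.*

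*(d) For a stability function on a finite-length heart, the stable factors of a rigid object are spherical.*

*Proof.* (a) Write an object as a shortest iterated extension of shifts of the $S_i$. Suppose $S_i[k]$ immediately precedes $S_j[l]$, with $k<l$. The connecting map $S_j[l]\to S_i[k+1]$ is zero or invertible. By minimality it is zero, so the factors can be exchanged. Thus the shifts can be arranged in nonincreasing order, and [Br, Lemma 3.2] gives the heart. Every nonzero object of the heart has some $S_j$ as a subobject, so each $S_i$ is simple.

(b) The first claim follows from [LC]. For the second, use the nonzero maps from the lowest cohomology object and to the highest one.

(c) Write the maps as $i$, $p$ and $\delta:B\to A[1]$. Let $u:A\to A[1]$. By duality $\operatorname{Hom}^2(B,A)=0$, so $u=vi$ for some $v:E\to A[1]$. Rigidity gives $i[1]v=0$, so $v=\delta w$ for some $w:E\to B$. Then $u=\delta wi=0$, since $wi\in\operatorname{Hom}(A,B)$. The argument for $B$ is dual.

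(d) By (c) we may assume that $E$ is semistable. Work in the category of semistable objects of its phase. Choose a stable subobject $F$, and let $A\subset E$ be maximal with all stable factors isomorphic to $F$. Then $\operatorname{Hom}(A,E/A)=0$, so $A$ and $E/A$ are rigid. Hence $\chi(A,A)>0$, and so
$$\chi(F,F)=2-\dim\operatorname{Hom}^1(F,F)>0.$$
The intersection form is even, so $F$ is spherical. Continue with $E/A$. ∎

The following argument is Seidel's [S3, §5].

**Lemma 3.** *Suppose a product of Dehn twists along spheres $V_i$ sends a brane $L$ to one isomorphic to $L[k]$, with $k\neq0$. Then $L$ is a summand of an object of $\langle V_i\rangle$.*

*Proof.* By (F4), there is a map $L\to L[k]$ with cone in $\langle V_i\rangle$. Its iterates $L\to L[mk]$ have the same property, and they vanish for large $m$. ∎

## 3. Special spheres as pseudoholomorphic curves

Define an almost complex structure $K_c$ by
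$$\operatorname{Re}(e^{-ic}\Omega)=\tilde g(K_c\,\cdot,\cdot).$$
Its complex lines are exactly the special Lagrangian planes of phase $c$ modulo $2\pi$. The form $\omega-i\rho^{-1}\operatorname{Im}(e^{-ic}\Omega)$ trivializes its canonical bundle. Both facts follow from the flat model, where $K_0$ has complex coordinates $x_1+ix_2$ and $y_1-iy_2$.

If $\rho\equiv1$, we call the structure *hyperkähler*. Then $K_c$ is integrable, with holomorphic symplectic form
$$\sigma_c=\omega-i\operatorname{Im}(e^{-ic}\Omega).$$

Positivity of intersections [MS] gives:

**(U)** Two special spheres of the same phase with negative intersection number coincide.

**Lemma 4.** *Let $X$ be hyperkähler, and let $C$ be a reduced compact $K_c$-curve, graded by $c$. Let $S$ be a compact special immersion of phase $c$ whose image contains no component of $C$. After an arbitrarily small Hamiltonian perturbation, $S$ avoids the singular points of $C$ and meets $C$ transversely, in points of degree $1$.*

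*Proof.* The images meet in finitely many points. Near each, take holomorphic Darboux coordinates for $\sigma_c$ and translate $S$ by a small generic vector. Translations are Hamiltonian for $\omega=\operatorname{Re}\sigma_c$, so they can be cut off. Sard's theorem gives transversality and avoidance of the singular points. At each intersection both branches are still holomorphic. The degree is therefore the integer $(\beta_1+\beta_2)/\pi\in(0,2)$. ∎

A *root* is a class $\alpha\in H_2(X;\mathbb Z)$ with $\alpha^2=-2$ and $\omega(\alpha)=0$. Call it *indecomposable* if $Z(\alpha)\ne0$ and it is not a sum of two or more classes $\beta$ satisfying
$$\beta^2\ge-2,\qquad \omega(\beta)=0,\qquad Z(\beta)\in\mathbb R_{>0}Z(\alpha).\tag{1}$$

**Lemma 5.** *Let $(\omega_s,J_s,\Omega_s)$, $0\le s\le 1$, be a smooth path along which $\alpha$ is an indecomposable root. Suppose that all special spheres of class $\alpha$, for all $s$, lie in one compact set. Then a special sphere of class $\alpha$ at $s=0$ extends to a smooth family of special spheres over $[0,1]$.*

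*Proof.* Rotate $\Omega_s$ so that $Z_s(\alpha)>0$. McLean's theorem in families [J2, §8.4] extends any special sphere of class $\alpha$ to nearby $s$. The extension is unique by (U).

For closedness, note that the spheres are pseudoholomorphic of bounded area. By Gromov compactness they subconverge to a stable map. Since $c_1=0$, adjunction shows that the classes of its underlying simple curves satisfy (1). Indecomposability leaves one simple curve, with multiplicity one. It is embedded by adjunction. ∎

On a K3 surface, Riemann–Roch shows that a nonzero integral $(1,1)$-class of square at least $-2$ is effective up to sign. We use three consequences.

- $Z(\gamma)\ne0$ for every root $\gamma$. Otherwise $\pm\gamma$ would be $J$-effective with zero area.
- An effective divisor $\gamma$ of square $-2$ has a smooth rational component $S$ with $S\cdot\gamma<0$.
- In the hyperkähler case, the class of a special sphere $S$ is indecomposable. Indeed, classes satisfying (1) are effective, whereas for each $n\geq1$ the only effective divisor of class $n[S]$ is $nS$.

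**Lemma 6.** *On a K3 surface, $(J,\Omega)$ is joined within $\mathscr K$ to a hyperkähler structure. The two structures have the same special spheres up to Hamiltonian isotopy, with the same phases. The construction is smooth in families.*

*Proof.* Let $\omega'$ be Yau's Ricci-flat form in the class $[\omega]$, and rescale $\Omega$ by a positive constant to make it hyperkähler. Apply Lemma 5 to the segment from $\omega'$ to $\omega$. Every $\omega'$-special sphere continues to an $\omega$-special sphere.

Conversely, let $E$ be an $\omega$-special sphere of phase $c$. Its class is effective for the hyperkähler $K_c$, so it has negative intersection with some $\omega'$-special sphere of phase $c$. By (U), $E$ is the continuation of that sphere.

Finally, pull everything back by Moser's isotopy. Lagrangian isotopies of spheres are Hamiltonian. ∎

## 4. Proof of Theorem A

We use the following facts about Kronheimer's ALE spaces $X_\zeta$ [Kr].

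- The surface $(X,J,\Omega)$ underlies $X_{(0,\zeta_2,\zeta_3)}$, where $Z=\zeta_2+i\zeta_3$.
- The lattice $H_2(X;\mathbb Z)$ is the negative definite root lattice, and $Z$ vanishes on no root.
- The Kähler form is $\omega_0=dd^c\psi$, where $\psi$ comes from the squared norm in the quotient construction. It is asymptotic to a multiple of the squared radius.
- If $\zeta_2$ vanishes on no root, then $(X_{(0,\zeta_2,0)},K_0)$ is the minimal resolution of $\mathbb C^2/\Gamma$. Its exceptional curves represent the simple roots determined by $\zeta_2$.

Fix $c$. Choose $c'>c$ so that no root has argument in $(c,c']$ modulo $\pi$. For Steps 1–4, rotate $\Omega$ so that $c'=\pi/2$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots determined by $\zeta_2=\operatorname{Re}Z$. Their arguments lie in $(c-\pi,c]$.

**Step 1: modifying $\omega$ at infinity.** Since $X$ is Stein, $\omega=dd^c\phi$. Fix a large $a$. On $\{\psi\le a+2\}$, take a regularized maximum of $\phi$ and $N(\psi-a-1)$ with $N\gg0$. Extend it by the latter function. This gives an exact Kähler form $\omega'$ that equals $\omega$ on $X_a=\{\psi\le a\}$ and $N\omega_0$ at infinity.

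**Step 2: constructing the spheres.** Follow the path $X_{(0,\zeta_2,s\zeta_3)}$, $0\le s\le1$, and then the segment from $\omega_0$ to $\omega'$. Throughout, $\operatorname{Re}Z=\zeta_2$. Classes satisfying (1) for $\alpha_i$ are therefore positive roots, so $\alpha_i$ is indecomposable.

The end of $X$ has no rational second homology, so every special sphere meets a fixed compact set. Special spheres are minimal for $\tilde g$, with area $|Z|$. Along the path the metrics $\tilde g$ are uniformly ALE, so the monotonicity formula confines the spheres to a compact set. Lemma 5 now continues the exceptional curves to $\omega'$-special spheres $S_1,\dots,S_r$, with phases in $(c-\pi,c]$.

Apply monotonicity again inside $X_a$, using the assumed bounds for the metric $\tilde g$ of $\omega$. It bounds the distance the spheres can reach, independently of $a$. So for large $a$ they lie in $X_a$ and are $\omega$-special. By (U), they do not depend on $a$.

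**Step 3: generation.** The potentials along our path define a Liouville homotopy. By [CE, Proposition 11.8], $(X,\omega')$ is therefore symplectomorphic to $X_{(0,\zeta_2,0)}$. Under this identification, $S_i$ is graded Hamiltonian isotopic to the exceptional curve $V_i$, graded by phase $0$. Hence
$$\operatorname{Hom}^k(S_i,S_j)=0\qquad(i\ne j,\ k\ne1).$$
By Lemma 2(a), the extension closure $\mathcal H$ of the $S_i$ is a bounded heart on $\langle S_i\rangle$.

The $V_i$ meet transversely according to the Dynkin diagram. Their union thus has a neighbourhood $W$ that is a rescaled ADE Milnor fibre, with the $V_i$ as a distinguished basis of vanishing cycles. Dilations of $\mathbb C^2/\Gamma$ rescale the symplectic form and preserve each $V_i$. So we may choose $W$ to contain any given brane $L$ in its interior.

Seidel [S2, §4] shows that a power of $\tau_{V_1}\cdots\tau_{V_r}$ is graded isotopic, relative to $\partial W$, to a map acting as a shift outside a collar. The shift is nonzero because the weights of an ADE singularity sum to more than its degree. Lemmas 3 and 2(b) give $L\in\langle S_i\rangle$.

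For a brane $L$ of $(X,\omega)$, choose $a$ with $L$ in the interior of $X_a$, and apply (F6). Thus $\langle S_i\rangle=\mathcal D$.

**Step 4: the heart.** We have $\mathcal H\subset\mathcal A_c$ by (F5). We have $\mathcal A_c\subset\mathcal H$ by Lemmas 1 and 2(b). This proves (1).

**Step 5: stability.** Since $\mathcal A$ has finite length, $(\mathcal A,iZ)$ is a stability condition [Br, Propositions 2.4 and 5.3].

To prove (3), we may shift so that $-\pi/2<c\le\pi/2$. We compare hearts as in the proof of [KS, Theorem 1.13]. Lemma 1 gives $\operatorname{Hom}^{<0}(\mathcal A,\mathcal A_c)=0$ and $\operatorname{Hom}^{<-1}(\mathcal A_c,\mathcal A)=0$. Hence
$$(\mathcal A\cap\mathcal A_c[1],\ \mathcal A\cap\mathcal A_c)$$
is a torsion pair in $\mathcal A$ [Po, Lemma 1.1.2]. Nonzero torsion objects have phase greater than $c$. Nonzero torsion-free objects have phase at most $c$.

A special brane of phase $c$ is torsion-free, as are its subobjects. So it is semistable.

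Conversely, a semistable object of phase $c$ has no torsion subobject, so it lies in $\mathcal A_c$. Its composition factors there are special spheres with phases in $(c-\pi,c]$. Their central charges sum to a point of the ray $e^{ic}\mathbb R_{>0}$, so all have phase $c$. By (F5), the object is a special brane.

The stable objects of phase $c$ are therefore the simple objects of $\mathcal A_c$ of phase $c$. Any special sphere of phase $c$ is an extension of these. It has negative intersection with one of them, and so equals it by (U). Finally, stable objects have only finitely many classes, which gives the support property. ∎

*Remark.* The bounds on $\tilde g$ were used only to confine the spheres. They can be dropped for $\{u^2+v^2=P(z)\}$ with the Euclidean form, including [KS, Example 1.8]. There, by (U), the $S_i$ are matching spheres over straight segments.

## 5. Flops and Dehn twists

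Let $X$ be a K3 surface with a hyperkähler structure $(\omega,\Omega_*)$. Put $\sigma_*=\omega-i\operatorname{Im}\Omega_*$. Let $\mathscr S$ be the space of holomorphic symplectic forms on the smooth manifold $X$ with real part $\omega$, in the $C^\infty$ topology. Each such form determines a complex structure, whose curves are $\omega$-Lagrangian.

Let $S$ be a smooth rational $\sigma_*$-curve of class $\alpha$, and let $s_\alpha$ be the reflection in $\alpha$. The Kuranishi family $\{X_b\}$ of the pair $(X,\sigma_*)$ is parametrized by its period $b$, near $[\sigma_*]$ in the quadric $b^2=0$.

We use the elementary modification, or flop, of [BR, §7]; see also [BW]. It gives biholomorphisms
$$F_b:X_b\to X_{s_\alpha b}\qquad(b(\alpha)\ne0)$$
that act on cohomology by $s_\alpha$. As $b\to[\sigma_*]$, they converge smoothly to the identity on compact subsets of $X\setminus S$.

**Lemma 7.** *Let $\sigma_j\to\sigma_*$ in $\mathscr S$. For large $j$:*

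*(a) If $\sigma_j(\alpha)=0$, then $S$ is Hamiltonian isotopic to a $\sigma_j$-curve.*

*(b) If $\sigma_j(\alpha)\ne0$, there are symplectomorphisms $f_j$, Hamiltonian isotopic to $\tau_S^{\pm1}$, such that $(f_j)_*\sigma_j\to\sigma_*$.*

*Proof.* Restrict the Kuranishi family to the submanifold $\operatorname{Re}b=[\omega]$. Moser's argument trivializes it as a smooth family $\sigma_b\in\mathscr S$. By Kuranishi's theorem, $\sigma_j=h_j^*\sigma_{b_j}$ with $h_j\to\mathrm{id}$ in $C^1$. Each $h_j$ preserves $\omega$, so it is Hamiltonian for large $j$. We may thus assume $\sigma_j=\sigma_{b_j}$.

By Kodaira–Spencer stability and Yau's theorem, there is a smooth family of hyperkähler structures with $\sigma_b=\omega-i\operatorname{Im}\Omega_b$. McLean's theorem extends $S$ to $\Omega_b$-special spheres $S_b$. The phase of $S_b$ is small and has the sign of $\operatorname{Im}Z_b(\alpha)$. This proves (a).

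For (b), put $b'=s_\alpha b$. The forms $F_b^*\sigma_{b'}$ and $\sigma_b$ are holomorphic and cohomologous, hence equal. So $F_b$ preserves $\omega$. Set $f_j=F_{b_j}$. It remains to identify its isotopy class.

Let $U$ be a Weinstein disc bundle around $S$. Outside a smaller disc bundle, $F_b$ is close to the identity. There its graph is that of a small closed one-form in a Weinstein neighbourhood of the diagonal. This form is exact, because $H^1(X\setminus S;\mathbb R)=0$. Cutting off a primitive gives a Hamiltonian diffeomorphism agreeing with $F_b$ outside $U$.

Thus $F_b$ is Hamiltonian isotopic to a map supported in $U$. The compactly supported symplectic mapping class group of $T^*S^2$ is generated by the Dehn twist [S1]. Hence $F_b$ is Hamiltonian isotopic to some $\tau_S^k$.

Grade $F_b$ so that it is close to the identity away from $S$. The graded Lagrangian planes on which $\operatorname{Im}\Omega\neq0$ form the connected components $\{l\pi<\theta<(l+1)\pi\}$. Since $F_b$ carries $\operatorname{Im}\Omega_b$ to $\operatorname{Im}\Omega_{b'}$, it matches the components for $b$ with those for $b'$. It preserves $l$, as one sees away from $S$.

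Suppose $S_b$ has positive phase. Then $S_{b'}$ has negative phase. So both
$$F_b(S_b)\cong S[-k]\qquad\text{and}\qquad S_{b'}[1]\cong S[1]$$
have $\Omega_{b'}$-phases in $(0,\pi)$. By Lemma 1 there are no negative-degree morphisms between them in either direction. This forces $k=-1$. In the opposite case, $k=1$. ∎

**Lemma 8.** *Let $\sigma_j\to\sigma_*$ in $\mathscr S$, and let $\gamma$ be a $\sigma_*$-effective root. Let $E_j$ be a smooth rational $\sigma_j$-curve of class $\gamma$. For large $j$, $E_j$ lies in the triangulated category generated by the smooth rational $\sigma_*$-curves of area at most $\int_\gamma\operatorname{Re}\Omega_*$.*

*Proof.* There are finitely many effective roots of bounded area, so we may induct on area. We may also pass freely to subsequences. Choose a smooth rational component $S$ of an effective divisor of class $\gamma$, with $\alpha=[S]$ satisfying $\alpha\cdot\gamma=-n<0$.

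If $\sigma_j(\alpha)=0$, then Lemma 7(a) and positivity of intersections show that $E_j$ is Hamiltonian isotopic to $S$.

Otherwise $\gamma\ne\alpha$. The root $s_\alpha\gamma=\gamma-n\alpha$ is then effective. Indeed, if its negative were effective, the equation $\gamma+(-s_\alpha\gamma)=n\alpha$ would force $\gamma$ to be a multiple of $\alpha$.

The curve $f_j(E_j)$ is holomorphic for $(f_j)_*\sigma_j\to\sigma_*$. Its class $s_\alpha\gamma$ has smaller area, so the induction hypothesis applies to it. Since $E_j\cong\tau_S^{\mp1}f_j(E_j)$ up to shift, (F4) completes the proof. ∎

We can now prove the two opening assertions of Theorem B.

**Dehn twists preserve accessibility.** Let $S$ be accessible. By Lemma 6 and a rotation of $\Omega$, we may assume that it is a $\sigma_*$-curve for a hyperkähler structure in $\mathscr K$. Choose $b$ as in the proof of Lemma 7, with $b(\alpha)\ne0$. Both $\Omega_b$ and $\Omega_{b'}$ belong to $\mathscr K$.

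The structures $F_b^*\Omega_{b'}$ and $\Omega_b$ have the same $\sigma$. They differ only in the choice of a Ricci-flat Kähler form for it. Convexity of the Kähler cone and Yau's theorem join them by a path with $\sigma$ fixed. Hence $F_b$ preserves $\mathscr K$. Hamiltonian diffeomorphisms also do, and therefore so do $\tau_S^{\pm1}$.

**Vanishing cycles are accessible.** Let $\pi:Y\to D$ be a one-nodal degeneration over a disc, with smooth Kähler total space. After shrinking $D$, the threefold $Y$ has a holomorphic volume form $\mu$.

Vey's Morse lemma [Ve] gives coordinates at the node in which $\mu=dz_1\wedge dz_2\wedge dz_3$ and $\pi=h(\sum z_j^2)$. Using a regularized maximum of local potentials, change the Kähler form within its class to a constant multiple of the Euclidean form near the node. The vanishing cycle is now the real sphere $\{z\in\mathbb R^3:\sum z_j^2=\varepsilon\}$. It is special for $\mu/d\pi$.

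Interpolate linearly back to the original Kähler form, and then parallel transport to $X$. By Moser's theorem, this gives a path of structures with fixed $\omega$. Along it the vanishing cycle moves by Lagrangian, hence Hamiltonian, isotopy. So it is accessible.

## 6. Wall-crossing and the proof of Theorem B

We adapt Bridgeland's deformation of Harder–Narasimhan filtrations [Br] to rigid objects.

Let $(\omega,\Omega_t)$, $0\le t\le1$, be a path of hyperkähler structures on a K3 surface. We identify gradings along the path. The classes of $\omega$, $\operatorname{Re}\Omega_t$ and $\operatorname{Im}\Omega_t$ span a maximal positive subspace of $H^2(X;\mathbb R)$. So, for a fixed norm, all roots satisfy
$$\|\gamma\|^2\le C_0\bigl(|Z_t(\gamma)|^2+2\bigr).$$
Thus only finitely many roots have bounded $|Z_t|$ for some $t$. Since $Z_t$ never vanishes on a root, there is a constant $C$ with
$$\Bigl|\frac{d}{dt}\log Z_t(\gamma)\Bigr|\le C\quad\text{for all roots }\gamma\text{ and all }t.\tag{2}$$

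Fix $t_*$ and $M>0$. Call $m(E)=|Z_{t_*}(E)|$ the *mass* of $E$. Let $\mathcal H_c$ be the extension closure of the $t_*$-special spheres of phase $c$. By Lemmas 4 and 2(a), it is a finite-length heart. Mass is additive on it.

Choose $\delta>0$ with $C\delta\le1/3$ such that the following hold for $|t-t_*|<\delta$ and all roots of mass at most $2M$:

(i) If $m(\beta)<m(\gamma)$, then $|Z_t(\beta)|<|Z_t(\gamma)|$.

(ii) Distinct real arguments of the numbers $Z_{t_*}(\gamma)$ differ by more than $2C\delta$.

By (2), $Z_t$ is a stability function on $\mathcal H_c$, with phases within $C\delta$ of $c$.

**Proposition 9.** *After shrinking $\delta$, the following holds for $|t-t_*|<\delta$. Up to isomorphism, the $t$-special spheres of mass at most $M$ are exactly the $Z_t$-stable spherical objects of mass at most $M$ in the categories $\mathcal H_c$. The phases agree.*

*Proof.* For a $t$-special sphere $E$, continue its phase as a branch of $\arg Z_s(E)$. Let $c(E)$ be the value at $s=t_*$.

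We first claim that, for small $\delta$, every such $E$ of mass at most $M$ lies in $\mathcal H_{c(E)}$. Otherwise there are counterexamples $E_j$ at times $t_j\to t_*$. After taking a subsequence and even shifts, their class and $c=c(E_j)$ are constant. Their phases $c_j$ tend to $c$.

Apply Lemma 8 to $\sigma_j=\omega-i\operatorname{Im}(e^{-ic_j}\Omega_{t_j})$. For large $j$, $E_j$ is generated by the finitely many $t_*$-special spheres of phase $c$ and mass at most $M$. The $\Omega_{t_j}$-phases of these spheres converge uniformly to $c$. Lemmas 1 and 2(b) give $E_j\in\mathcal H_c$, a contradiction.

We now induct on mass. Assume the proposition for all masses smaller than $m\le M$.

*A $t$-special sphere $E$ of mass $m$ is stable.* If not, it has a proper stable subobject $F$ of phase at least that of $E$. By Lemma 2(d), $F$ is spherical. By induction it is a $t$-special sphere. The nonzero map $F\to E$ contradicts Lemma 1 if the phases differ, and Lemma 4 if they agree.

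*A stable spherical object $F\in\mathcal H_c$ of mass $m$ is $t$-special.* Let $\varphi$ be its $Z_t$-phase. The root $[F]$ is effective for the complex structure $K_\varphi$ at time $t$. So there is a $t$-special sphere $E$ of phase $\varphi$ with
$$[E]\cdot[F]<0,\qquad |Z_t(E)|\le|Z_t(F)|.$$
By (2), $m(E)\le e^{2/3}M<2M$. Then (i) gives $m(E)\le m$, and (ii) gives $c(E)=c$. Hence $E$ is a stable object of $\mathcal H_c$.

Since $\chi(E,F)>0$, duality gives a nonzero map $E\to F$ or $F\to E$. These objects are stable of the same phase, so the map is an isomorphism. ∎

*Proof of Theorem B(1).* By Lemma 6, we may take a hyperkähler path with $L$ special at time $0$, and prove the assertion at time $1$.

A *$t$-filtration* is a presentation $L\in E_1*\cdots*E_l$ by $t$-special spheres of nonincreasing phases. Its *weight* is $\sum|Z_t(E_i)|$. Put $w=|Z_0(L)|$ and $M=2e^Cw$. For any $t_*$, and $|t-t_*|<\delta$, we have two operations.

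*From $t$ to $t_*$.* Take a $t$-filtration of weight at most $M/2$. Each factor has mass at most $M$, so $E_i\in\mathcal H_{c(E_i)}$. By (ii), the numbers $c(E_i)$ are nonincreasing. Refining by composition series gives a $t_*$-filtration.

*From $t_*$ to $t$.* Take a $t_*$-filtration of weight at most $M$. Group the factors of equal phase into objects $A_i\in\mathcal H_{c_i}$. Since $L$ is rigid, Lemmas 1 and 2(c) show that each $A_i$ is rigid. Refine $A_i$ into its $Z_t$-stable factors. These are spherical by Lemma 2(d), and hence $t$-special by Proposition 9. By (ii), the result is a $t$-filtration.

By (2) and the triangle inequality, either operation multiplies the weight by at most $e^{C|t-t_*|}$.

Consider the set of $t$ such that, for every $s\le t$, there is an $s$-filtration of weight at most $e^{Cs}w$. It contains $0$. It is closed by the first operation and open by the second. So it contains $1$.

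Grouping equal phases and using (F5) gives the branes $A_i$. Their uniqueness follows from Lemma 1, by the usual argument for Harder–Narasimhan filtrations.

*Proof of (2).* The maps $A_1\to L$ and $L\to A_k$ are nonzero, since otherwise the corresponding triangle would split, contradicting Lemma 1. Applying Lemma 1 to these maps gives the two bounds. By (F5), $L$ is represented on the disjoint union of the $A_i$. This brane attains both bounds, and the criterion for $L\in\mathcal A_c$ follows.

*Proof of (3).* If $k>1$, then $A=A_1$ gives such a triangle. So the absence of such triangles implies that $L\cong A_1$ is special.

Conversely, let $L$ be special of phase $\varphi$, and suppose such a triangle exists. Then $\min\theta_A>\varphi$ or $\varphi>\max\theta_B$. So one of the maps $A\to L$ and $L\to B$ vanishes. Thus $A[1]$ is a summand of $B$, or $B[-1]$ is a summand of $A$. Both contradict $\operatorname{Hom}^{-1}(A,B)=0$.

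*Proof of (4).* By (2), all the sphere factors of $L$ lie in $\mathcal A_c$. If there were more than one, splitting off the first would give an excluded triangle. ∎

## 7. Proof of Theorem C

We replace the cusp of a holomorphic curve by an arbitrarily small exact Lagrangian filling. Exact fillings of the trefoil are well known [EHK]. We build one directly from a curve with purely imaginary periods, a condition that goes back to Boutroux.

**Step 1: a cuspidal curve.** The surface $(X,K_c)$ is projective, since $\gamma$ is an integral $(1,1)$-class of positive square. Choose a point $p$, local coordinates $(z,w)$ there, and an ample divisor $H$. Let $\mathcal I$ be the ideal $(w^2-z^3)+\mathfrak m_p^7$, cosupported at $p$.

For large $n$, let $C$ be the zero set of a general section of $\mathcal I(nH)$. It has an ordinary cusp at $p$, and it is smooth elsewhere by Bertini's theorem. It is connected and locally irreducible, hence irreducible.

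We can choose coordinates with
$$C=\{w^2=z^3\},\qquad \sigma_c=dw\wedge dz.$$
To see this, first put $C$ in this form and rescale, so that $\sigma_c=u\,dw\wedge dz$ with $u(0)=1$. Let $\mathcal E=2z\partial_z+3w\partial_w$, and solve $(\mathcal E+5)v=u-1$ by power series. The Moser vector field $-v\mathcal E/(1+s(u-1))$ is tangent to $C$, and its flow gives the required coordinates.

**Step 2: an exact cubic.** Consider the connected family of smooth curves
$$\Sigma_{a,b}=\{w^2=z^3+az+b\}.$$
Regard $\eta=[w\,dz]$ as a cohomology class on the compactified elliptic curve, and put $Q=i\int\eta\cup\bar\eta$.

If $a=0$, the automorphism $z\mapsto e^{2\pi i/3}z$ has the same eigenvalue on $w\,dz$ and on $dz/w$. So $\eta\in H^{1,0}$ and $Q\ge0$.

If $b=0$, the automorphism $(z,w)\mapsto(-z,iw)$ has eigenvalues $-i$ and $i$ on these two forms. So $\eta\in H^{0,1}$ and $Q\le0$.

Hence $Q=0$ for some smooth member, and its periods are collinear over $\mathbb R$. The scaling $(z,w)\mapsto(\nu^2z,\nu^3w)$ multiplies periods by $\nu^5$. We thus obtain a smooth cubic $\Sigma$ on which $\operatorname{Re}(w\,dz)$ is exact.

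**Step 3: the filling.** At infinity, both $\Sigma$ and the cusp are graphs over the connected double cover of a neighbourhood of $z=\infty$. The corresponding one-forms $\operatorname{Re}(w\,dz)$ differ by $dG$, where $G=O(|z|^{1/2})$ and $|dG|=O(|z|^{-1/2})$.

Cut off $G$ on $R\le|z|\le2R$. For large $R$, the two sheets $w=\pm z^{3/2}+O(|z|^{-1/2})$ remain disjoint. We obtain an exact embedded Lagrangian $\Sigma'$ that equals the cusp outside a compact set. It is Lagrangian isotopic to $\Sigma$, so its Maslov class vanishes.

Let $\Phi_s(z,w)=(s^2z,s^3w)$. For small $s>0$, replace the cusp of $C$ by $\Phi_s(\Sigma')$. This gives a closed embedded Lagrangian $L_s\subset X$. It agrees with $C$ outside a neighbourhood of $p$ that shrinks as $s\to0$. The gluing annulus is connected, so $L_s$ has a grading equal to $c$ outside that neighbourhood.

The maps $\Phi_s$ form a reparametrized Liouville flow, whose Liouville form vanishes on the cusp. This form is exact on $\Sigma'$. Since the end of $\Sigma'$ is connected, it has a compactly supported primitive. The isotopy $L_s$ is therefore exact, hence Hamiltonian.

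By (F2) and (F3), the $L_s$ support isomorphic branes. Call this object $L$. It is nonzero because $\chi(L,L)=-C^2\ne0$.

**Step 4: morphisms.** Let $A\in\mathcal A_c$ be supported on $P\sqcup S$, where $P$ has phases in $(c-\pi,c)$ and $S$ is special of phase $c$.

The image of $S$ does not contain $C$. Indeed, a holomorphic map from a compact Riemann surface onto $C$ factors through the normalization, so it is not an immersion over $p$.

Apply Lemma 4, followed by a smaller generic Hamiltonian perturbation. Now $A$ avoids $p$ and is transverse to $C$. The points of $C\cap S$ have degree $1$. The points of $C\cap P$, as generators from $C$ to $P$, have degree
$$(c-\theta_P+\beta_1+\beta_2)/\pi\in(0,3).$$
For small $s$, these are all the intersections of $L_s$ with $A$. Thus $\operatorname{Hom}^k(L,A)=0$ for $k\ne1,2$.

By duality there are no negative-degree morphisms from $\mathcal A_c$ to $L$ either. If $\mathcal A_c$ were a bounded heart on a subcategory containing $L$, Lemma 2(b) would give $L\in\mathcal A_c$. Then $\operatorname{Hom}(L,L)=0$, a contradiction. This proves (1).

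**Step 5: the quartic.** Use Moser's theorem to identify $\omega$ with the Fubini–Study form. Place $X$ in a Lefschetz pencil $\{F+tG=0\}$ with a smooth fibre at $t=\infty$.

The forms $\Omega_t=\operatorname{Res}\bigl(\mathrm{vol}/(F+tG)\bigr)$ trivialize the relative canonical bundle over $\mathbb C$, and $t\Omega_t$ extends over $\infty$. The graded monodromy around a large circle is therefore Hamiltonian isotopic to the shift $[\pm2]$. It is also the product of the Dehn twists along the vanishing cycles $V_i$.

By Lemma 3, $L$ is a summand of an object of $\langle V_i\rangle$. By Theorem B, each $V_i$ is an extension of special spheres. Hence $\langle V_i\rangle\subset\langle\mathcal A_c\rangle$.

Suppose that $\mathcal A_c$ were admissible abelian. It is closed under extensions by (F5), so it would be a bounded heart on $\langle\mathcal A_c\rangle$ [BBD, Proposition 1.3.13]. By Lemma 2(b), this category would contain $L$, contradicting (1). This proves (2). ∎
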